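\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\newtheorem*{TheoremD}{Theorem D}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Vol}{Vol}

\title{\large\bf On the measure of maximal entropy for geodesic flows\\ on rank $1$ manifolds without conjugate points}
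\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed Riemannian manifold without conjugate points which has rank $1$, in the sense that its Green bundles are transverse on a nonempty open set. We prove that the geodesic flow has a unique measure of maximal entropy, and that the singular set has strictly smaller entropy, whenever $\pi_1(M)$ is acylindrically hyperbolic or $\dim M\le 3$. This extends the theorems of Knieper and of Liu, Wang and Wu for nonpositive curvature and for no focal points. We do not assume visibility, divergence of geodesic rays, continuity of the Green bundles or an entropy gap. We also prove that the geodesic flow of every closed manifold without conjugate points is entropy-expansive at all scales, and that geodesic spheres have purely exponential volume growth when $\pi_1(M)$ is acylindrically hyperbolic.
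\end{abstract}

\section{Introduction and main results}

This article concerns the measures of maximal entropy of geodesic flows without conjugate points. Throughout, $M=X/\Gamma$ is a closed connected $C^\infty$ Riemannian manifold of dimension $n\ge2$ without conjugate points, $X$ is its universal cover, and $\Gamma=\pi_1(M)$. Any two points $x,y\in X$ are joined by a unique geodesic $[x,y]$, and the distance $d$ is smooth off the diagonal. We write $c_v$ for the geodesic with initial vector $v$, and $\phi=(\phi^t)$ for the geodesic flow on $SM$ or $SX$. Subsets of $SM$ are identified with their preimages in $SX$. Let $h$ be the topological entropy of $\phi$. By \cite{Man,FM}, it equals the exponential growth rate of the volume of balls in $X$. A \emph{measure of maximal entropy} (MME) is a $\phi$-invariant probability measure on $SM$ with entropy $h$.

In negative curvature the MME is unique by a theorem of Bowen \cite{Bo2}. Knieper \cite{Kn1} proved uniqueness for rank $1$ manifolds of nonpositive curvature, and showed that the singular set has entropy less than $h$. Liu, Wang and Wu \cite[Theorem A]{LWW} obtained both statements for rank $1$ manifolds without focal points. These proofs use the flat strip theorem and monotonicity properties of the distance between geodesics. Neither is available if one excludes only conjugate points.

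Climenhaga, Knieper and War \cite{CKW} proved uniqueness for surfaces of genus at least $2$ without conjugate points. In higher dimensions they assumed a background metric of negative curvature, divergence of geodesic rays, residual finiteness of $\Gamma$, and an entropy gap for non-expansive measures. Mamani and Ruggiero \cite{MR} (see also Wu \cite{Wu}) assumed that $X$ is a visibility manifold, together with either the entropy gap, or continuous Green bundles and a hyperbolic closed geodesic. Recently Knieper \cite{Kn2} treated Gromov hyperbolic, residually finite $\Gamma$ under the divergence property. He requires either that non-expansive measures have entropy less than $h$, or that the expansive set has interior points and the flow is entropy-expansive at a large scale. In all these results $\Gamma$ is Gromov hyperbolic. So they do not contain \cite{Kn1,LWW}, where $\Gamma$ may have a subgroup $\mathbb Z^2$.

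To define the rank we recall Green's construction \cite{Gr}. For $v\in S_pX$ and $T>0$ let $G_T(v)$ be the Hessian of $d(\cdot,c_v(T))$ at $p$. The triangle inequality shows that $G_T(v)$ is nonincreasing in $T$ and that $G_T(v)+G_{T'}(-v)\ge0$. Put
\[
G(v)=\lim_{T\to\infty}G_T(v),\qquad Q(v)=G(v)+G(-v)\ge 0 .
\]
The graphs of $-G(v)$ and $G(-v)$ over $v^\perp$ are the stable and unstable \emph{Green bundles}. They are invariant under the flow, but need not be continuous.

\begin{definition}
Let $\rank(v)=\dim\ker Q(v)$, so that $\rank(v)=1$ exactly when the Green bundles are transverse at $v$. The \emph{regular set} $\reg$ is the interior of $\{v\in SM\mid \rank(v)=1\}$, and $\sing=SM\setminus\reg$. We say that $M$ has \emph{rank $1$} if $\reg\ne\emptyset$.
\end{definition}

Without focal points, $\ker Q(v)$ corresponds to the parallel Jacobi fields along $c_v$, and the vectors of rank $1$ form an open set. So we recover the notions of \cite{Kn1,LWW}.

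\begin{definition}[cf.~\cite{Os}]
An isometric action is \emph{acylindrical} if for each $\epsilon$ there are $D$ and $C$ such that, for any two points at distance at least $D$, at most $C$ group elements move both points by at most $\epsilon$. A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a Gromov hyperbolic space.
\end{definition}

For $\Gamma$ this is a condition on the topology of $M$ alone. It holds if $\Gamma$ is Gromov hyperbolic, or hyperbolic relative to proper subgroups. It also holds if $M$ carries some rank $1$ metric without focal points (Remark \ref{rem:focal}). An ergodic measure is called \emph{hyperbolic} if its Lyapunov exponents transverse to the flow are all nonzero. Our main result is the following.

\begin{TheoremA}
Let $M$ be a closed rank $1$ manifold without conjugate points. Suppose that $\pi_1(M)$ is acylindrically hyperbolic, or that $\dim M\le3$. Then
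\begin{enumerate}
\item the geodesic flow has a unique measure of maximal entropy $\mu$; it is hyperbolic, $\mu(\reg)=1$, and $\supp\mu=\overline{\reg}$;
\item $\htop(\phi|_{\sing})<h$.
\end{enumerate}
\end{TheoremA}

Theorem A contains \cite[Theorem A]{LWW}. It also contains the uniqueness theorem of \cite{MR,Wu} for continuous Green bundles, because there a hyperbolic closed geodesic lies in $\reg$.

Much of the proof does not involve the rank. Call two ergodic measures on $SM$ \emph{parallel} if they are the marginals of a probability measure on $(SX\times SX)/\Gamma$ which is invariant under $\phi^t\times\phi^t$. The \emph{expansive set} $\E$ consists of the vectors $v$ such that every geodesic $c$ in $X$ with $\sup_t d(c(t),c_v(t))<\infty$ is a time shift of $c_v$. It is an invariant $G_\delta$ set.

\begin{TheoremB}
Let $M$ be a closed manifold without conjugate points with acylindrically hyperbolic fundamental group. Then any two ergodic measures of maximal entropy are parallel. The measure of maximal entropy is unique in each of the following cases:
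\begin{enumerate}
\item some ergodic MME is hyperbolic;
\item $\pi_1(M)$ is Gromov hyperbolic, and $\E$ has nonempty interior or has positive measure for some MME.
\end{enumerate}
\end{TheoremB}

By Ruelle's inequality, case (1) covers the surfaces in \cite{CKW}. Case (2) gives the two uniqueness theorems of \cite{Kn2} without divergence, residual finiteness or entropy-expansiveness as hypotheses. The last of these properties in fact always holds. For $v\in SX$ and $\rho>0$ let
\[
Z_\rho(v)=\{w\in SX\mid d(c_v(t),c_w(t))\le\rho\ \text{ for all } t\in\R\}.
\]

\begin{TheoremC}
Let $M$ be any closed manifold without conjugate points. Then the geodesic flow is entropy-expansive at every scale: $\htop(\phi^1,Z_\rho(v))=0$ for all $v\in SX$ and $\rho>0$.
\end{TheoremC}

Entropy-expansiveness was known for manifolds with bounded asymptote \cite{LW} and for surfaces; the general case is left open in \cite{Kn2}. The other ingredient of Theorems A and B is a growth estimate.

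\begin{TheoremD}
Let $M$ be a closed manifold without conjugate points with acylindrically hyperbolic fundamental group. There is $C\ge1$ such that the geodesic spheres in $X$ satisfy
\[
C^{-1}e^{hr}\le\Vol S(x,r)\le Ce^{hr}\qquad\text{for all } x\in X,\ r\ge1 .
\]
\end{TheoremD}

This extends \cite{Kn0} and \cite[Theorem C]{LWW}. The underlying orbit count is due to Coornaert \cite{Co} for Gromov hyperbolic groups, and to Yang \cite{Ya} for actions with a strongly contracting element. We need no such element.

Two questions remain open. We do not know whether rank $1$ forces $\Gamma$ to be acylindrically hyperbolic when $n\ge4$. Nor can we prove uniqueness for all metrics without conjugate points when $\Gamma$ is Gromov hyperbolic. By Theorem B, every ergodic MME of a counterexample would have a zero exponent transverse to the flow. We do not discuss mixing or the counting of closed geodesics.

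Our method does not use an ideal boundary. We concatenate, in $\Gamma$, orbit segments that are typical for two MMEs. By the growth estimate many of these products coincide, and this forces typical geodesics of the two measures to run side by side.

Section \ref{sec:geom} collects the geometric facts, which hold for all closed manifolds without conjugate points. Theorems C and D are proved in Sections \ref{sec:exp} and \ref{sec:growth}. Section \ref{sec:mme} contains the proof of Theorem B, and Section \ref{sec:gap} that of Theorem A. The letter $C$ denotes constants whose value may change from line to line.

\section{Geometric properties of manifolds without conjugate points}\label{sec:geom}

\subsection{The distance function and the Green bundles}

For $x\neq y$ let $V(x,y)\in S_xX$ be the initial vector of $[x,y]$. It is minus the gradient of $d(\cdot,y)$ at $x$. We use the Sasaki distance on $SX$.

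\begin{lemma}\label{lem:hess}
The Hessian of $d:X\times X\to\R$ is bounded on $\{d\ge1\}$. In particular $G$ is bounded, and $V$ has bounded derivative on $\{d\geq 1\}$.
\end{lemma}

\begin{proof}
Let $c$ be a geodesic and $T\ge2$. Then
\[
T+2-d(c(-1),x)-d(y,c(T+1))\le d(x,y)\le d(x,c(1))+T-2+d(c(T-1),y),
\]
with equalities at $(x,y)=(c(0),c(T))$. Since $M$ is compact, the outer functions have uniformly bounded Hessians at this point. Compactness also covers the range $1\le d\le2$.
\end{proof}

The sum and the difference of two unit vectors are orthogonal. This gives the following fact, which we use twice.
\begin{itemize}
\item[$(*)$] Let $u_1,u_2$ be unit vectors at a point of a hypersurface $\Sigma$. If $u_1+u_2$ is orthogonal to $\Sigma$ and $u_1-u_2$ is transverse to $\Sigma$, then $u_1+u_2=0$.
\end{itemize}

Trivialize the normal bundle of $c_v$ by parallel translation, and let $\mathcal R(t)$ be the curvature operator in the Jacobi equation $J''+\mathcal RJ=0$. Both $U(t)=-G(\phi^tv)$ and $G(-\phi^tv)$ solve the Riccati equation $U'+U^2+\mathcal R=0$. Define $S_v(t)$ on $v^\perp$ by $S_v'=US_v$ and $S_v(0)=I$. For an ergodic measure $\nu$, let $\chi$ be the almost sure value of $\lim_{t\to\infty}\frac1t\log\|S_v(t)\|$. By the standard tempering lemma of Oseledets theory, for each $\epsilon>0$ there is a measurable function $K\ge1$, finite $\nu$-a.e., with
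\begin{equation}\label{eq:temper}
\|S_v(t)\|\le K(v)e^{(\chi+\epsilon)t}\quad(t\ge0),\qquad K(\phi^tv)\le K(v)e^{\epsilon|t|}\quad(t\in\R).
\end{equation}
The next lemma is known (cf.~\cite{FM,Ar}), and we include the short proof.

\begin{lemma}\label{lem:lyap}
We have $\chi\le0$. The following are equivalent: $\nu$ is hyperbolic; $\chi<0$; $\rank(v)=1$ for $\nu$-a.e.~$v$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:hess}, a perpendicular Jacobi field satisfies $|J'(0)+G_T(v)J(0)|\le C|J(T)|$ for $T\ge1$. So the stable Oseledets space $E^s$ lies in the stable Green bundle. That bundle is Lagrangian, and hence lies in the symplectic complement $E^s\oplus E^0$ of $E^s$. Thus $\chi\le0$, and $\chi<0$ if and only if $E^0=0$. In this case the Green bundles are $E^s$ and $E^u$, which are transverse.

Conversely, suppose that the least eigenvalue $q(v)$ of $Q(v)$ on $v^\perp$ is positive a.e. If $J'=UJ$, the two Riccati equations give
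\[
\langle QJ,J\rangle'=-|QJ|^2\le-q\,\langle QJ,J\rangle .
\]
Integrate this up to times at which $q(\phi^tv)$ is bounded below. Birkhoff's theorem yields $2\chi\le-\int q\,d\nu<0$.
\end{proof}

\subsection{Geodesics through the regular set}

\begin{proposition}\label{prop:reg}
Let $O\subset\reg$ be open and nonempty. There are $v\in SX$ and $\kappa>0$ such that, for all large $T$, the segment $[x,y]$ has a tangent vector in $O$ whenever $d(x,c_v(0))\le\kappa T$ and $d(y,c_v(T))\le\kappa T$.
\end{proposition}

\begin{proof}
As a pointwise limit of continuous sections, $G$ is continuous at each point of a residual set. Choose $u\in O$ such that $G$ is continuous at $u$ and $-u$. Let $q>0$ be the least eigenvalue of $Q(u)$ on $u^\perp$. We first prove a version of Ballmann's lemma on rank $1$ geodesics \cite{Ba}.

\smallskip\noindent
\emph{Claim.} There is $\theta\in(0,1)$ such that, if $d(p,x),d(p,y)\ge2$ and both $V(p,y)$ and $-V(p,x)$ are within $\theta$ of $u$, then $[x,y]$ has a tangent vector in $O$.
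\smallskip

Put $f=d(x,\cdot)+d(\cdot,y)$ and $\Sigma=\exp_p\{\xi\perp V(p,y)\mid|\xi|\le r\}$. For $z\in\Sigma$, the vectors $V(z,y)$ and $-V(z,x)$ are within $\theta+Cr$ of $u$, by Lemma \ref{lem:hess}. Moreover
\[
\operatorname{Hess}_z f\ge G(V(z,y))+G(V(z,x)).
\]
If $r$ and $\theta$ are small, the right side is close to $Q(u)$. Then $f$ has second derivative at least $q/2$ along the radial geodesics of $\Sigma$. Since $|\nabla f(p)|\le C\theta$, we get $f\ge f(p)-C\theta r+qr^2/4$ on $\partial\Sigma$. Fix $r$ small, and then $\theta$ much smaller. The minimum of $f|_\Sigma$ is then attained at an interior point $z$, and $(*)$ gives $V(z,x)=-V(z,y)$. So $[x,y]$ passes through $z$ with tangent vector $V(z,y)\in O$. This proves the claim.

By Birkhoff's theorem for the Liouville measure, there are $v$ and $\beta>0$ such that, for large $T$, the times $t\in[0,T]$ at which $\phi^tv$ is within $\theta/2$ of $\Gamma u$ have measure at least $\beta T$. Let $x,y$ be as in the statement, and let $\theta_y(t)$ be the angle between $\phi^tv$ and $V(c_v(t),y)$. By the first variation formula,
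\[
\int_0^T(1-\cos\theta_y(t))\,dt=T+d(c_v(T),y)-d(c_v(0),y)\le2\kappa T .
\]
The same bound holds for the angle $\theta_x(t)$ between $\phi^tv$ and $-V(c_v(t),x)$. Consider the times at which one of these angles is at least $\theta/2$, or $c_v(t)$ is within $2$ of $x$ or $y$. They have measure at most $4\kappa T/(1-\cos(\theta/2))+8$, which is less than $\beta T$ for small $\kappa$ and large $T$. So the claim applies at some $p=c_v(t)$, with a translate of $u$.
\end{proof}

\subsection{Dependence of a typical geodesic on its endpoints}

\begin{proposition}\label{prop:ends}
Let $\nu$ be an ergodic measure.
\begin{enumerate}
\item For every $\epsilon>0$ there are Borel sets $\Omega_T\subset SM$ and numbers $\rho_T$, with $\nu(\Omega_T)\to1$ and $\rho_T\to0$ as $T\to\infty$, such that the following holds in $X$. If $v\in\Omega_T$ and $d(c_v(t),c_w(t))\le e^{-\epsilon T}$ for $t=0$ and $t=T$, then $\phi^tw$ is within $\rho_T$ of $\phi^tv$ for all $t\in[0,T]$.
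\item If $\nu$ is hyperbolic, there are compact sets $\Lambda\subset SM$ of measure arbitrarily close to $1$, each with constants $\lambda,\delta_0>0$, such that the following holds. Let $T\ge2$ and $v,\phi^Tv\in\Lambda$. Let $\xi_0\perp v$ and $\xi_1\perp\phi^Tv$ have length at most $\delta\le\delta_0$. Then
\[
d(\exp\xi_0,\exp\xi_1)=T+\tfrac12\langle G(v)\xi_0,\xi_0\rangle+\tfrac12\langle G(-\phi^Tv)\xi_1,\xi_1\rangle+O(\delta^3+\delta^2e^{-\lambda T}),
\]
where the implied constant depends only on $\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Fermi coordinates along $c_v$. A \emph{graph} is a curve $t\mapsto\exp_{c_v(t)}Y(t)$, $0\le t\le T$, with $Y\perp c_v'$ and $|Y|+|Y'|<r_0$. Here $r_0$ is small and depends only on $M$. The length element of a graph is
\begin{equation}\label{eq:length}
1+\tfrac12\big(|Y'|^2-\langle\mathcal RY,Y\rangle\big)+O\big((|Y|+|Y'|)^3\big).
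\end{equation}
If it parametrizes a geodesic, then $Y''+\mathcal RY=\mathcal N$ with $|\mathcal N|\le C(|Y|+|Y'|)^2$. Put $Z=Y'-UY$. The Riccati equation gives $Z'=-UZ+\mathcal N$. Writing $S(t,s)=S_{\phi^sv}(t-s)$, we obtain
\begin{equation}\label{eq:duhamel}
\begin{aligned}
Z(t)&=S(T,t)^*Z(T)-\int_t^TS(s,t)^*\mathcal N(s)\,ds,\\
Y(t)&=S(t,0)Y(0)+\int_0^tS(t,s)Z(s)\,ds .
\end{aligned}
\end{equation}
Here $|\mathcal N|\le C(|Y|+|Z|)^2$. If $|Y(0)|,|Y(T)|\le\delta$, then $|Z(T)|\le C\delta$ by Lemma \ref{lem:hess}.

Both parts use the following continuity argument. Let $m$ be the supremum of $|Y|+|Z|$ multiplied by a continuous weight $\ge1$. Suppose that, for some $A\ge1$, all geodesic graphs with $|Y(0)|,|Y(T)|\le\delta$ satisfy
\begin{equation}\label{eq:boot}
m\le A(\delta+m^2).
\end{equation}
If $A^2\delta$ is small enough and $|\xi_0|,|\xi_1|\le\delta$, then $[\exp\xi_0,\exp\xi_1]$ is a graph with $m\le2A\delta$. Indeed, the segments $[\exp\tau\xi_0,\exp\tau\xi_1]$ depend smoothly on $\tau\in[0,1]$, we have $m=0$ at $\tau=0$, and \eqref{eq:boot} excludes the value $m=2A\delta$.

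(1) Take $K$ from \eqref{eq:temper} with $\epsilon/11$ in place of $\epsilon$, and let $\Omega_T=\{K\le e^{\epsilon T/11}\}$. Since $\chi\le0$, for $v\in\Omega_T$ we have $\|S(t,s)\|\le e^{2\epsilon T/11}$ whenever $0\le s\le t\le T$. So for large $T$, \eqref{eq:duhamel} gives \eqref{eq:boot} with $A=e^{5\epsilon T/11}$.

Let $w$ be as in the statement. By Lemma \ref{lem:hess}, $c_w$ crosses the normal discs at $c_v(0)$ and $c_v(T)$ within $\delta=Ce^{-\epsilon T}$ of their centers. As $A^2\delta\to0$, the part of $c_w$ between the crossings is a graph with $m\le2A\delta$. Both geodesics are minimizing, so their time parameters differ by $O(A\delta)$ along the graph. Thus we may take $\rho_T=CA\delta$.

(2) Put $\lambda=-\chi/2$ and take $K$ from \eqref{eq:temper} with $\epsilon=\lambda/8$. Let $\check K$ be the corresponding function for the image of $\nu$ under $v\mapsto-v$, which has the same exponents. Choose $\Lambda$ so that $K(v)$ and $\check K(-v)$ are bounded on it. With $\varrho(t)=\min\{t,T-t\}$, we have
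\[
\|S(t,s)\|\le Ce^{\epsilon\varrho(s)-\lambda(t-s)}\qquad(0\le s\le t\le T).
\]
Let $m=\sup_t e^{\lambda\varrho(t)/2}(|Y|+|Z|)$, so that $|\mathcal N(s)|\le Cm^2e^{-\lambda\varrho(s)}$. Since $\varrho$ is $1$-Lipschitz,
\[
\int_0^Te^{-\lambda|t-s|-a\varrho(s)}\,ds\le\frac2\epsilon\, e^{-a\varrho(t)}\qquad\text{for }0\le a\le\lambda-\epsilon .
\]
Hence \eqref{eq:duhamel} gives, in turn,
\[
|Z(t)|\le C(\delta+m^2)e^{-(\lambda-2\epsilon)\varrho(t)},\qquad |Y(t)|\le C(\delta+m^2)e^{-(\lambda-3\epsilon)\varrho(t)} .
\]
This is \eqref{eq:boot} with $A$ independent of $T$. So for small $\delta$ our segment is a graph with $m\le C\delta$.

The first line of \eqref{eq:duhamel} at $t=0$ now shows that $Y'(0)=-G(v)\xi_0+O(\delta^2+\delta e^{-\lambda T})$. Reversing time, we get $Y'(T)=G(-\phi^Tv)\xi_1$ up to the same error. Because of the weight, $\int_0^T(|Y|+|Y'|)^3\,dt=O(\delta^3)$. Integrating \eqref{eq:length} by parts, we find that the length is $T+\frac12\langle Y',Y\rangle\big|_0^T+O(\delta^3)$, as required.
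\end{proof}

\subsection{Measures parallel to a hyperbolic measure}

The following facts about the displacement function $d_\gamma(x)=d(x,\gamma x)$ will replace the flat strip theorem.

\begin{lemma}[Croke--Schroeder \cite{CS}; see {\cite[Section 2]{IK}}]\label{lem:CS}
Let $\gamma\in\Gamma\setminus\{1\}$. Every critical point of $d_\gamma$ is a global minimum, and $\min d_{\gamma^j}=|j|\min d_\gamma$ for all $j\in\mathbb Z$. Every nonempty set $\{d_\gamma<a\}$ is path connected.
\end{lemma}

\begin{proposition}\label{prop:hyp}
Let $\omega$ be an invariant probability measure on $(SX\times SX)/\Gamma$ whose first marginal $\nu$ is ergodic and hyperbolic. Then $c_w$ is a time shift of $c_v$ for $\omega$-a.e.~$(v,w)$. In particular, $\nu$ is parallel to no other ergodic measure.
\end{proposition}

\begin{proof}
Take $\Lambda$ as in Proposition \ref{prop:ends}(2). By Lemma \ref{lem:lyap} and Lusin's theorem, we may assume that the rank is $1$ on $\Lambda$, and that $G(v)$ and $G(-v)$ are continuous there. By Poincar\'e recurrence, for a.e.~$(v,w)$ with $v\in\Lambda$ there are $T_k\to\infty$ and $\gamma_k\in\Gamma$ with
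\[
\phi^{T_k}v\in\Lambda,\qquad \gamma_k^{-1}(\phi^{T_k}v,\phi^{T_k}w)\to(v,w).
\]
We claim that $c_w$ passes through $p=c_v(0)$. Suppose not, and write $p'=c_w(0)$ and $d_k=d_{\gamma_k}$. Proposition \ref{prop:ends}(2) gives, uniformly for small $\xi\perp v$,
\[
d_k(\exp_p\xi)=T_k+\tfrac12\langle Q(v)\xi,\xi\rangle+O(|\xi|^3)+o(1)\qquad(k\to\infty).
\]
Fix a small $\delta<d(p,c_w)/2$ and let $\Sigma=\exp_p\{\xi\perp v\mid|\xi|\le\delta\}$. There is $b\in(0,1)$ such that, for large $k$, the set $W=\{d_k<T_k+b\}$ is disjoint from $\partial\Sigma$. It contains $p$ and $p'$, because $d_k=T_k+o(1)$ at both points.

In particular $d_k|_\Sigma$ attains its minimum at an interior point $z$. We have
\[
\nabla d_k(z)=-V(z,\gamma_kz)-V(z,\gamma_k^{-1}z).
\]
By Lemma \ref{lem:hess}, $V(z,\gamma_k^{\pm1}z)$ is within $C\delta+o(1)$ of $\pm v$. So $z$ is a critical point of $d_k$ by $(*)$. Lemma \ref{lem:CS} gives $\min d_k=d_k(z)\ge T_k-1$, and therefore
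\begin{equation}\label{eq:powers}
d(x,\gamma_k^jx)\ge|j|(T_k-1)\qquad(x\in X,\ j\in\mathbb Z).
\end{equation}

For $x\in W$ let $\beta_x$ be the broken line formed by the segments $[\gamma_k^jx,\gamma_k^{j+1}x]$, $j\in\mathbb Z$. By the triangle inequality $d_k\le d_k(x)$ on $\beta_x$, so $\beta_x$ avoids $\partial\Sigma$. By \eqref{eq:powers}, the segments with $j\ne-1,0$ have distance at least $T_k-3$ from $x$.

Let $k$ be large. The two segments of $\beta_p$ at $p$ leave $p$ in directions close to $\pm v$, and $\exp_p$ is injective. So $\beta_p$ meets $\Sigma$ only at $p$, where it crosses from one side to the other. The two segments of $\beta_{p'}$ at $p'$ converge to the two halves of $c_w$, by Lemma \ref{lem:hess}. So $\beta_{p'}$ misses $\Sigma$. However, Lemma \ref{lem:CS} provides a path from $p$ to $p'$ in $W$. It induces a proper homotopy from $\beta_p$ to $\beta_{p'}$ which avoids $\partial\Sigma$. Such a homotopy preserves the intersection number with $\Sigma$ modulo $2$. This contradiction proves the claim.

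Let $\nu(\Lambda)\to1$ and use invariance. For a.e.~$(v,w)$, the geodesic $c_w$ passes through $c_v(0)$ and $c_v(1)$, so the two geodesics have the same image. Recurrence excludes opposite orientations. The last assertion follows because $v$ and $w$ have the same Birkhoff averages.
\end{proof}

\section{Entropy-expansiveness of the geodesic flow}\label{sec:exp}

Fix $o\in X$ and a bounded Borel fundamental domain $\F\ni o$. Define $\psi:X\to\Gamma$ by $x\in\psi(x)\F$, and put
\[
\gamma_t(v)=\psi(c_v(0))^{-1}\psi(c_v(t)).
\]
This is well defined for $v\in SM$, and $\gamma_{s+t}(v)=\gamma_s(v)\gamma_t(\phi^sv)$. Each $\gamma_t$ takes finitely many values, so we may also regard it as a finite partition of $SM$.

\begin{proposition}\label{prop:entropy}
Let $\nu$ be ergodic, and let $\mathcal P$ be a finite Borel partition of $SM$ with $\nu(\partial\mathcal P)=0$. Put $\mathcal P^m=\bigvee_{i=0}^{m-1}\phi^{-i}\mathcal P$. Then $H_\nu(\mathcal P^m\mid\gamma_m)=o(m)$. Consequently
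\[
h_\nu(\phi)=\lim_{m\to\infty}\frac1mH_\nu(\gamma_m)=\inf_{m\ge1}\frac1mH_\nu(\gamma_m).
\]
\end{proposition}

\begin{proof}
Fix $\epsilon>0$. Divide $\F$ into at most $Ce^{n\epsilon m}$ Borel cells of diameter at most $e^{-\epsilon m}$, and translate the cells by $\Gamma$. Lift each $v\in SM$ so that $c_v(0)\in\F$. Let $\mathcal Q_m$ be the partition of $SM$ according to the cells containing $c_v(0)$ and $c_v(m)$. Then
\[
H_\nu(\mathcal Q_m\mid\gamma_m)\le2n\epsilon m+C .
\]
Take $\Omega_m$ and $\rho_m$ from Proposition \ref{prop:ends}(1). In each atom of $\mathcal Q_m$ that meets $\Omega_m$, choose a representative. Let $v\in\Omega_m$ have representative $v^*$, and let $0\le i<m$. Then $\phi^iv$ and $\phi^iv^*$ lie in the same element of $\mathcal P$, unless $\phi^iv$ is within $\rho_m$ of $\partial\mathcal P$. So $\mathcal Q_m$ determines $\phi^{-i}\mathcal P$ with an error probability which tends to $0$ uniformly in $i$. By Fano's inequality,
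\[
H_\nu(\mathcal P^m\mid\mathcal Q_m)\le\sum_{i=0}^{m-1}H_\nu(\phi^{-i}\mathcal P\mid\mathcal Q_m)=o(m).
\]
As $\epsilon$ is arbitrary, the first assertion follows.

By the cocycle identity $H_\nu(\gamma_m)$ is subadditive, so the limit exists and equals the infimum. It is at least $h_\nu(\phi)$, because $\mathcal P$ can have arbitrarily small diameter. It is at most $h_\nu(\phi)$, because $\gamma_m$ is determined by $\gamma_1\circ\phi^i$, $0\le i<m$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The space $\mathcal Z=\{(v,w)\mid w\in Z_\rho(v)\}/\Gamma$ is compact and invariant under the diagonal flow. The first projection $\mathcal Z\to SM$ is a factor map with fibers $Z_\rho(v)$. By the conditional variational principle \cite{DS}, the supremum of the topological entropies of the fibers equals $\sup_\omega(h_\omega-h_\nu)$. Here $\omega$ ranges over the invariant measures on $\mathcal Z$, and $\nu$ is the first marginal of $\omega$. By averaging over time and ergodic decomposition, it suffices to consider $\omega$ which are ergodic for the flow.

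The map $\mathcal Z\to SM\times SM$ is boundedly finite-to-one, so it preserves entropy. Thus $h_\omega$ can be computed from partitions $\mathcal P\times\mathcal P$, where $\partial\mathcal P$ is null for both marginals. On $\mathcal Z$, the value $\gamma_m(v)$ determines $\gamma_m(w)$ up to a number of choices which is independent of $m$. Applying Proposition \ref{prop:entropy} to both marginals gives
\[
H_\omega(\mathcal P^m\times\mathcal P^m)\le H_\nu(\gamma_m)+o(m).
\]
Hence $h_\omega\le h_\nu$.
\end{proof}

In particular the entropy is upper semi-continuous in the measure (cf.~\cite{Bo1}). So the restriction of $\phi$ to any nonempty closed invariant set has an ergodic measure of maximal entropy.

\section{Acylindrical hyperbolicity and volume growth of geodesic spheres}\label{sec:growth}

In this section and the next, $\Gamma$ is acylindrically hyperbolic. It then contains a non-abelian free group, so $h>0$. By a theorem of Balasubramanya \cite{Bal}, $\Gamma$ has a possibly infinite generating set whose Cayley graph $\T$ is quasi-isometric to a tree, and on which the action is acylindrical and non-elementary. We write
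\[
|\gamma|=d_\T(1,\gamma),\qquad\|\gamma\|=d(o,\gamma o),\qquad\Gamma_t=\{\gamma\in\Gamma\mid\|\gamma\|\le t\}.
\]
Cutting $[x,y]$ into pieces of length at most $1$, we find $L\geq 1$ with
\begin{equation}\label{eq:lip}
d_\T(\psi x,\psi y)\le L\,d(x,y)+L\qquad(x,y\in X).
\end{equation}

The next lemma is a form of the extension lemma; compare \cite{Ya,Fu}.

\begin{lemma}\label{lem:ext}
There are $r,C>0$ and a finite set $F\subset\Gamma$, with $|f|\ge2r$ for $f\in F$, such that the following holds. Call $(a,f,b)\in\Gamma\times F\times\Gamma$ \emph{aligned} if $|afb|\ge|a|+|f|+|b|-r$.
\begin{enumerate}
\item For all $a,b\in\Gamma$ there is $f\in F$ such that $(a,f,b)$ is aligned.
\item For each $g\in\Gamma$ and each integer $u$, at most $C$ aligned triples satisfy $afb=g$ and $|a|=u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta$ be the constant in the four-point condition for the Gromov product of $\T$. There are three independent loxodromic elements $g_1,g_2,g_3$ \cite{Os}. Choose $r_1$ which bounds $(g_i^k|g_j^k)_1+\delta$ for all $i\ne j$ and $k\in\mathbb Z$. Put $r=4r_1+2\delta$ and $F=\{g_1^k,g_2^k,g_3^k\}$, with $k$ large.

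At most one $f\in F$ has $(a^{-1}|f)_1>r_1$, and at most one has $(f^{-1}|b)_1>r_1$. Take a remaining $f$. Then $(1|a)_{af}\ge|f|-r_1>r_1+\delta$ and $(a|afb)_{af}\le r_1$. The four-point condition forces $(1|afb)_{af}\le r_1+\delta$, and (1) follows.

Let $\alpha$ be a geodesic in $\T$ from $1$ to $g$, and set $\alpha(u)=g$ for $u>|g|$. By hyperbolicity there is $r'$, depending only on $r$ and $\delta$, such that for $e\in\Gamma$
\begin{equation}\label{eq:near}
|e|+d_\T(e,g)\le|g|+2r\quad\Longrightarrow\quad d_\T(e,\alpha(|e|))\le r' .
\end{equation}
For a triple as in (2), this applies to $e=a$ and $e=af$, and we have $u+|f|-r\le|af|\le u+|f|$. Let $(a,f,b)$ and $(a_0,f,b_0)$ be two such triples with the same $f$. Then $aa_0^{-1}$ moves both $a_0$ and $a_0f$ by at most $2r'+r$. These points have distance $|f|$, while $r$ and $r'$ do not depend on $k$. For large $k$, acylindricity gives (2).
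\end{proof}

The next proof combines a differential inequality for the Poincar\'e series with submultiplicativity. We borrow this device from the theory of self-avoiding walks; see Hutchcroft \cite{Hu}.

\begin{proposition}\label{prop:growth}
There is $C\ge1$ with $C^{-1}e^{ht}\le\#\Gamma_t\le Ce^{ht}$ for all $t\ge0$.
\end{proposition}

\begin{proof}
Put $u_j=e^{-hj}\#\Gamma_j$. Cutting $[o,\gamma o]$ shows that $\Gamma_{j+k}\subset\Gamma_j\Gamma_C\Gamma_k$. So $u_{j+k}\le Cu_ju_k$. Since $u_j^{1/j}\to1$, Fekete's lemma gives the lower bound.

Let $P(s)=\sum_\gamma e^{-s\|\gamma\|}$ for $h<s\le h+1$. An aligned triple with product $g$ has $|a|\le|g|$. So by Lemma \ref{lem:ext}(2) and \eqref{eq:lip}, there are at most $C(1+\|g\|)$ such triples. Also $\|afb\|\le\|a\|+\|b\|+C$. Lemma \ref{lem:ext}(1) therefore gives
\[
P(s)^2\le C\sum_{g\in\Gamma}(1+\|g\|)e^{-s\|g\|}\le-C'P'(s).
\]
Thus $(1/P)'\ge1/C'$, and $P(s)\le C'/(s-h)$. With $s=h+1/m$ we obtain
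\[
\sum_{j=0}^mu_j\le e\sum_{j\ge0}e^{-sj}\#\Gamma_j\le\frac{e\,P(s)}{1-e^{-h}}\le C''m .
\]
Hence $u_j\le3C''$ for more than half of the indices $0\le j\le m$. So for some $j$, both $u_j$ and $u_{m-j}$ are at most $3C''$. Then $u_m\le Cu_ju_{m-j}$ is bounded independently of $m$.
\end{proof}

\begin{proof}[Proof of Theorem D]
By Proposition \ref{prop:growth} and cocompactness, $\Vol B(x,t)$ is comparable to $e^{ht}$, uniformly in $x$ and $t\ge1$. For a large fixed $t_0$, the same then holds for $\int_t^{t+t_0}\Vol S(x,s)\,ds$. By Lemma \ref{lem:hess}, spheres of radius at least $1$ have bounded mean curvature. So $\log\Vol S(x,s)$ is uniformly Lipschitz in $s\ge1$, and the integral is comparable to $\Vol S(x,t)$.
\end{proof}

\section{Uniqueness of the measure of maximal entropy}\label{sec:mme}

\subsection{Walls in the universal cover}

Since $\T$ is quasi-isometric to a tree, it has the bottleneck property (cf.~\cite{Bal}). That is, there is $\Delta_0$ such that every path between the endpoints of a geodesic of $\T$ comes within $\Delta_0$ of each point of the geodesic. Put $\Delta=\Delta_0+r'+2L$, and for $p\in\T$ define the \emph{wall}
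\[
W(p)=\{x\in X\mid d_\T(\psi x,p)\le\Delta\}.
\]
Fix $D\ge2\Delta+2L$ so large that acylindricity with $\epsilon=4\Delta$ applies to points at distance at least $D-2\Delta$. By \eqref{eq:lip}, the walls $W(p)$ and $W(q)$ have distance at least $1$ if $d_\T(p,q)\ge D$.

Part (2) of the next lemma is a version of the geometric separation property used in \cite{MS}.

\begin{lemma}\label{lem:walls}
\begin{enumerate}
\item Let $\alpha$ be a geodesic in $\T$, and let $u\le u_1<\dots<u_k\le u'$ with $u_{i+1}-u_i\ge D$. Suppose that $\psi x$ and $\psi y$ are within $r'$ of $\alpha(u)$ and $\alpha(u')$ respectively. Then $[x,y]$ contains points $z_1,\dots,z_k$, in this order, with $z_i\in W(\alpha(u_i))$.
\item For every $K$ there is $R(K)$ with the following property. Let $d_\T(p,q)\ge D$, $x,z\in W(p)$ and $x',z'\in W(q)$. If $d(x,x')\le K$ and $d(z,z')\le K$, then $d(x,z)\le R(K)$.
\end{enumerate}
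\end{lemma}

\begin{proof}
(1) Subdivide $[x,y]$ by points $x_0,\dots,x_l$ with consecutive distances at most $1$. Join $\alpha(u),\psi x_0,\dots,\psi x_l,\alpha(u')$ successively by geodesics of $\T$. Let $t_i$ be the first time at which this path is within $\Delta_0$ of $\alpha(u_i)$. Follow the path up to $t_{i+1}$, and then a geodesic to $\alpha(u_{i+1})$. The new path comes within $\Delta_0$ of $\alpha(u_i)$, but its final geodesic does not, as $D>2\Delta_0$. Hence $t_i<t_{i+1}$. Let $z_i$ be the last point $x_j$ whose image has been reached by time $t_i$, or $x_0$ if there is none.

(2) We may assume $\psi x=1$. Put $g=\psi z$, $k=\psi x'$ and $k'=g^{-1}\psi z'$. Then $k$ and $k'$ lie in a finite set depending only on $K$, and
\[
|k|\ge D-2\Delta,\qquad|g|\le2\Delta,\qquad d_\T(gk',k)\le2\Delta .
\]
If $g$ and $g_0$ satisfy these inequalities for the same $k,k'$, then $gg_0^{-1}$ moves $1$ and $k$ by at most $4\Delta$. By acylindricity, $g$ lies in a finite set depending only on $K$.
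\end{proof}

\subsection{Overlaps of typical geodesics}

For $E\subset SM$ and a given integer $T$, an \emph{$E$-segment} is a geodesic segment in $X$ whose length is in $[T,2T]$ and whose initial and terminal vectors belong to $E$.

The next proposition is the central step. Its first estimate follows Bowen \cite{Bo3}. The idea of counting concatenations of orbit segments typical for two MMEs appears, for expansive systems, in Pavlov \cite{Pa}.

\begin{proposition}\label{prop:overlap}
There is $C_1$ with the following property. Let $\nu_1,\nu_2$ be ergodic MMEs, let $E_1,E_2$ be Borel sets with $\nu_j(E_j)\ge3/4$, and let $w\in\Gamma$. Then there are $\eta,R_w>0$ such that, for every large integer $T$ and $N=\lfloor\eta T\rfloor$, there exist $E_1$-segments $\sigma,\sigma_-$, an $E_2$-segment $\sigma_+$, and points
\[
p_i\in\T,\qquad x_i,z_i\in W(p_i)\qquad(1\le|i|\le N)
\]
satisfying:
\begin{enumerate}
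\item[(a)] the terminal point $y_-$ of $\sigma_-$ is within $C_1$ of $o$, and the initial point $y_+$ of $\sigma_+$ is within $C_1$ of $wo$;
\item[(b)] the $z_i$ lie on $\sigma$, the $x_i$ with $i<0$ on $\sigma_-$, and the $x_i$ with $i>0$ on $\sigma_+$, each in the order of their indices;
\item[(c)] $d_\T(p_{\pm i},p_{\pm(i+1)})=D$ for $1\le i<N$, and $d_\T(\psi y_\pm,p_{\pm i})\le iD+r'$ for $1\le i\le N$;
\item[(d)] for each sign, $d(x_{\pm i},z_{\pm i})\le R_w$ for at least $2N/3$ indices $i\in[1,N]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A_j(m)=\gamma_m(E_j\cap\phi^{-m}E_j)\subset\Gamma$ and $s=\nu_j(\gamma_m\in A_j(m))$. Then $s\ge1/2$. By Proposition \ref{prop:growth}, $\gamma_m$ takes at most $C_0e^{hm}$ values, for some $C_0\ge1$. Proposition \ref{prop:entropy} gives
\[
hm\le H_{\nu_j}(\gamma_m)\le\log2+s\log\#A_j(m)+(1-s)\log(C_0e^{hm}).
\]
Therefore $\#A_j(m)\ge(2C_0)^{-2}e^{hm}$.

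Consider all triples $(m,a,b)$ with $T\le m\le2T$, $a\in A_1(m)$ and $b\in A_2(3T-m)$. There are at least $(2C_0)^{-4}Te^{3hT}$ of them. For each, choose $f',f\in F$ such that $(w,f',b)$ and $(a,f,wf'b)$ are aligned, and put
\[
g=afwf'b\in\Gamma_{3T+\|w\|+C}.
\]
By Proposition \ref{prop:growth}, some $g$ arises from at least $C^{-1}e^{-h\|w\|}T$ triples. Fix this $g$.

Only boundedly many of these triples share a value of $|a|$. Indeed, Lemma \ref{lem:ext}(2) bounds the number of pairs $(a,f)$, the element $f'$ then determines $b$, and $m$ is within a constant of $\|a\|$. So $|a|$ takes at least $3\eta'T$ values, with $\eta'>0$ independent of $T$. Choose a triple $(m,a,b)$ with a median value, and a triple $(\bar m,\bar a,\bar b)$ with the largest value. For large $T$,
\[
\eta'T\le|a|\le|\bar a|-\eta'T,\qquad|\bar a|\le|g| .
\]
For the first triple put $e=afwf'$. Alignment gives $|a|\le|e|\le|a|+|w|+C$. It also shows that \eqref{eq:near} applies to $a$, $\bar a$ and $e$, where $\alpha$ is a geodesic from $1$ to $g$.

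By the definition of $A_j(m)$, there are $E_1$-segments $\sigma_-$ from $\F$ to $a\F$ and $\sigma$ from $\F$ to $\bar a\F$. There is also an $E_2$-segment $\sigma_+$ from $e\F$ to $g\F$. Put $\eta=\eta'/(2D)$ and
\[
p_{-i}=\alpha(|a|-iD),\qquad p_i=\alpha(|e|+iD)\qquad(1\le i\le N).
\]
For large $T$, all these parameters lie in $[0,|\bar a|]$. Lemma \ref{lem:walls}(1) provides the points $x_i$ and $z_i$, and (b) and (c) hold. Translate the whole configuration by $(af)^{-1}$. Then $y_-\in f^{-1}\F$ and $y_+\in wf'\F$, which gives (a).

Finally let $K=16/\eta$. The segments have length at most $2T$. So at most $4T/K=\eta T/4$ indices $1\le i<N$ satisfy $d(x_i,x_{i+1})>K$ or $d(z_i,z_{i+1})>K$. For the other indices, Lemma \ref{lem:walls}(2) gives $d(x_i,z_i)\le R(K)$. The negative side is the same, and (d) holds with $R_w=R(K)$.
\end{proof}

\begin{proposition}\label{prop:parallel}
Any two ergodic MMEs $\nu_1,\nu_2$ are parallel.
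\end{proposition}

\begin{proof}
By Egorov's theorem, choose $E_j$ on which the forward orbit averages converge to $\nu_j$ uniformly in the weak$^*$ topology. Apply Proposition \ref{prop:overlap} with $w=1$. Extend $\sigma$ and $\sigma_+$ to complete geodesics, parametrized from their initial points.

For the positive indices $i$ in (d), write $z_i=\sigma(t_i)$ and $x_i=\sigma_+(s_i)$. The $t_i$ are at least $1$ apart. Since both geodesics are minimizing, the numbers $s_i-t_i$ differ from each other by at most $2R_w$. If $\tau$ is the first of them, then $d(\sigma(t_i),\sigma_+(t_i+\tau))\le3R_w$ for all these $i$.

Let $I=[\min t_i,\max t_i+1]$, so that $2N/3\le|I|\le2T+1$. Let $\omega_T$ be the image of the normalized Lebesgue measure on $I$ under
\[
t\mapsto(\sigma'(t),\sigma_+'(t+\tau))\in(SX\times SX)/\Gamma .
\]
The pairs whose foot points have distance at most $3R_w+2$ form a compact set. For large $T$ it has $\omega_T$-measure at least $\eta/4$. So a subsequence of $\omega_T$ converges vaguely to a nonzero finite invariant measure $\omega$.

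Since $|I|$ is comparable to $T$, the choice of $E_j$ shows that the marginals of $\omega_T$ tend to $\nu_1$ and $\nu_2$. Hence the marginals of $\omega$ are bounded above by $\nu_1$ and $\nu_2$. By ergodicity they are multiples of these measures, and it remains to normalize $\omega$.
\end{proof}

\subsection{The support of a measure of maximal entropy}

We now let $w$ vary. The argument uses superlinear divergence, as in \cite{MS}. Related tracking and counting results for word metrics are due to Choi \cite{Ch} and to Ding and Yang \cite{DY1,DY2}.

\begin{proposition}\label{prop:support}
Let $\nu$ be an ergodic MME and $\kappa>0$. There is $C_\kappa$ such that, for all $x,y\in X$, some geodesic segment tangent to $\supp\nu$ begins within $\kappa\,d(x,y)+C_\kappa$ of $x$ and ends within $\kappa\,d(x,y)+C_\kappa$ of $y$.
\end{proposition}

\begin{proof}
We use Proposition \ref{prop:overlap} twice, with $\nu_1=\nu_2=\nu$ and $E_1=E_2=E$.

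By Kingman's theorem, $|\gamma_t(v)|/|t|$ converges a.e.~to a constant $\ell$ as $t\to\pm\infty$. Suppose that $\ell=0$. Take $w=1$, and let $E$ be a set on which the convergence is uniform. Then $\psi(\sigma)$ has diameter $o(T)$ in $\T$. But by the construction of the $p_i$ we have $d_\T(\psi z_1,\psi z_N)\ge(N-1)D-2\Delta$. So $\ell>0$.

Hence there are $A$ and a Borel set $E\subset\supp\nu$ with $\nu(E)\ge3/4$ such that
\[
|t|\le A(1+|\gamma_t(v)|)\qquad(v\in E,\ t\in\R).
\]
By cocompactness we may assume $x=o$ and $y=wo$. Apply Proposition \ref{prop:overlap} to this $E$ and $w$. By (c), there is $B$ independent of $w$ and $T$ with
\begin{equation}\label{eq:linear}
d(y_\pm,x_{\pm i})\le Bi\qquad(1\le i\le N).
\end{equation}
Choose $K>2B+1$ with $(B+1)/(K-2B-1)\le\kappa$. Let $m_\pm$ be the least $i\ge1$ such that
\[
d(x_{\pm i},z_{\pm i})\le R(K)+i .
\]
By (d), these indices exist once $T$ is so large that $2N/3\ge R_w$.

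For $1\le i<m_+$, Lemma \ref{lem:walls}(2) shows that $d(x_i,x_{i+1})+d(z_i,z_{i+1})>K$. The same holds on the negative side. Put $m=m_++m_-$ and add up these inequalities. Since $\sigma$ and $\sigma_\pm$ are minimizing, (b) and \eqref{eq:linear} give
\[
K(m-2)\le Bm+d(z_{-m_-},z_{m_+}).
\]
On the other hand, the route through $x_{-m_-},y_-,y_+,x_{m_+}$ shows that
\[
d(z_{-m_-},z_{m_+})\le2R(K)+m+Bm+\|w\|+2C_1 .
\]
Therefore $(K-2B-1)m\le\|w\|+2R(K)+2C_1+2K$. Both $d(z_{-m_-},o)$ and $d(z_{m_+},wo)$ are at most
\[
R(K)+(B+1)m+C_1\le\kappa\|w\|+C_\kappa,
\]
with $C_\kappa$ independent of $w$. The required segment is the part of $\sigma$ from $z_{-m_-}$ to $z_{m_+}$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The first assertion is Proposition \ref{prop:parallel}. An MME exists by Section \ref{sec:exp}, and almost all ergodic components of an MME are MMEs. So it suffices to compare ergodic MMEs. Case (1) now follows from Proposition \ref{prop:hyp}.

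In case (2), $X$ is Gromov hyperbolic. We first show that $\E\subset\supp\nu$ for every ergodic MME $\nu$. Let $v\in\E$, and apply Proposition \ref{prop:support} with $\kappa=1/10$ to $c_v(-T)$ and $c_v(T)$. Geodesic quadrilaterals in $X$ are uniformly thin. So for large $T$, the resulting segment passes within a fixed distance of every point of $c_v([-T/2,T/2])$. Letting $T\to\infty$, we obtain a geodesic tangent to $\supp\nu$ at bounded distance from $c_v$. It is a time shift of $c_v$, so $v\in\supp\nu$.

Under either hypothesis of (2), some ergodic MME $\nu_1$ therefore has $\nu_1(\E)>0$, and hence $\nu_1(\E)=1$. Let $\nu_2$ be any ergodic MME, and let $\omega$ be given by Proposition \ref{prop:parallel}. By recurrence, for $\omega$-a.e.~$(v,w)$ the distance $d(c_v(t),c_w(t))$ is bounded along sequences tending to $+\infty$ and to $-\infty$. By thinness of quadrilaterals it is bounded on $\R$. So $c_w$ is a time shift of $c_v$, and $\nu_2=\nu_1$.
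\end{proof}

\section{Rank $1$ manifolds and the entropy gap}\label{sec:gap}

\begin{proof}[Proof of Theorem A]
Suppose first that $\Gamma$ is acylindrically hyperbolic, and let $\mu$ be an ergodic MME. Let $O\subset\reg$ be open and nonempty, and take $v$ and $\kappa$ from Proposition \ref{prop:reg}. Apply Proposition \ref{prop:support} with $\kappa/2$ to $c_v(0)$ and $c_v(T)$. For large $T$, the resulting segment has a tangent vector in $O$. So $O$ meets $\supp\mu$, and we conclude that $\reg\subset\supp\mu$.

The set $\reg$ is open, nonempty and invariant. By ergodicity $\mu(\reg)=1$, and so $\supp\mu=\overline{\reg}$. By Lemma \ref{lem:lyap}, $\mu$ is hyperbolic. By Theorem B(1) it is the only MME. If $\htop(\phi|_{\sing})=h$, then the closed invariant set $\sing$ carries an MME, by Section \ref{sec:exp}. This contradicts $\mu(\sing)=0$, and (2) follows.

Now let $n\le3$. Invariant measures lift to finite covers and project from them with the same entropy and exponents. So we may assume that $M$ is orientable. We show that $\Gamma$ is then acylindrically hyperbolic.

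Suppose not. If $n=2$, then $\Gamma=\mathbb Z^2$. If $n=3$, a theorem of Minasyan and Osin \cite{MO} shows that $\Gamma$ has an infinite cyclic normal subgroup or is virtually polycyclic. In the latter case $\Gamma$ is virtually abelian, since this is true of all its solvable subgroups (\cite{CS,Le}; see \cite[Section 1]{IK}). In each case some $z\in\Gamma\setminus\{1\}$ has a finite conjugacy class.

Let $\nu$ be an ergodic measure with $\nu(\reg)=1$. It is hyperbolic by Lemma \ref{lem:lyap}. Choose a vector according to $\nu$, lift it to $v\in SX$, and choose a conjugate $z'$ of $z$ uniformly. The distribution of $(v,z'v)$ in $(SX\times SX)/\Gamma$ does not depend on the lifts, and it is invariant under the flow. By Proposition \ref{prop:hyp}, $z$ preserves $c_v$ for $\nu$-a.e.~$v$. By ergodic decomposition, the same holds for Liouville-a.e.~$v\in\reg$. But at each $p\in X$, only the vectors $\pm V(p,zp)$ can have this property. This is impossible, since $\reg$ is open and nonempty.
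\end{proof}

\begin{remark}\label{rem:focal}
We check that Theorem A covers every closed rank $1$ manifold without focal points. By \cite[Section 2]{LWW}, some $\gamma\in\Gamma$ has a rank $1$ axis $c$. Moreover, there are disjoint neighborhoods $U_\pm$ of $c(\pm\infty)$ in $\overline X=X\cup X(\infty)$, and constants $R,N$, with two properties. Every segment from $U_-\cap X$ to $U_+\cap X$ meets $B(c(0),R)$, and $\gamma^{\pm m}(\overline X\setminus U_\mp)\subset U_\pm$ for $m\ge N$.

Put $k(y)=\min\{k\mid y\in\gamma^kU_-\}$ for $y\in X$. Then $y\in\gamma^jU_-$ for $j\ge k(y)+N$, and $y\in\gamma^jU_+$ for $j<k(y)-N$. So $[y,y']$ passes within $R$ of $\gamma^jc(0)$ whenever $k(y)+N\le j<k(y')-N$. Thus the equivariant projection $y\mapsto\gamma^{k(y)}c(0)$ makes $\gamma$ a contracting element in the sense of Sisto \cite{Si}. A group which acts properly with a contracting element and is not virtually cyclic is acylindrically hyperbolic \cite{Si,Os}.
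\end{remark}

\begin{thebibliography}{99}\small

\bibitem{Ar} M.-C. Arnaud, Green bundles, Lyapunov exponents and regularity along the supports of the minimizing measures, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 29 (2012).

\bibitem{Bal} S. Balasubramanya, Acylindrical group actions on quasi-trees, \emph{Algebr. Geom. Topol.} 17 (2017); arXiv:1602.03941.

\bibitem{Ba} W. Ballmann, Axial isometries of manifolds of non-positive curvature, \emph{Math. Ann.} 259 (1982).

\bibitem{Bo1} R. Bowen, Entropy-expansive maps, \emph{Trans. Amer. Math. Soc.} 164 (1972).

\bibitem{Bo2} R. Bowen, Maximizing entropy for a hyperbolic flow, \emph{Math. Systems Theory} 7 (1973).

\bibitem{Bo3} R. Bowen, Some systems with unique equilibrium states, \emph{Math. Systems Theory} 8 (1974).

\bibitem{Ch} I. Choi, Acylindrically hyperbolic groups and counting problems, arXiv:2504.20985.

\bibitem{CKW} V. Climenhaga, G. Knieper and K. War, Uniqueness of the measure of maximal entropy for geodesic flows on certain manifolds without conjugate points, \emph{Adv. Math.} 376 (2021); arXiv:1903.09831.

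\bibitem{Co} M. Coornaert, Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov, \emph{Pacific J. Math.} 159 (1993).

\bibitem{CS} C. Croke and V. Schroeder, The fundamental group of compact manifolds without conjugate points, \emph{Comment. Math. Helv.} 61 (1986).

\bibitem{DY1} L. Ding and W. Yang, Sublinear projection tracking in acylindrically hyperbolic groups, arXiv:2607.25555.

\bibitem{DY2} L. Ding and W. Yang, Growth gaps and exponential genericity in acylindrically hyperbolic groups, arXiv:2607.25578.

\bibitem{DS} T. Downarowicz and J. Serafin, Fiber entropy and conditional variational principles in compact non-metrizable spaces, \emph{Fund. Math.} 172 (2002).

\bibitem{FM} A. Freire and R. Ma\~n\'e, On the entropy of the geodesic flow in manifolds without conjugate points, \emph{Invent. Math.} 69 (1982).

\bibitem{Fu} K. Fujiwara, The rates of growth in an acylindrically hyperbolic group, arXiv:2103.01430.

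\bibitem{Gr} L. W. Green, A theorem of E. Hopf, \emph{Michigan Math. J.} 5 (1958).

\bibitem{Hu} T. Hutchcroft, Self-avoiding walk on nonunimodular transitive graphs, \emph{Ann. Probab.} 47 (2019).

\bibitem{IK} S. Ivanov and V. Kapovitch, Manifolds without conjugate points and their fundamental groups, \emph{J. Differential Geom.} 96 (2014); arXiv:1205.4455.

\bibitem{Kn0} G. Knieper, On the asymptotic geometry of nonpositively curved manifolds, \emph{Geom. Funct. Anal.} 7 (1997).

\bibitem{Kn1} G. Knieper, The uniqueness of the measure of maximal entropy for geodesic flows on rank 1 manifolds, \emph{Ann. of Math.} 148 (1998).

\bibitem{Kn2} G. Knieper, Uniqueness of the measure of maximal entropy for geodesic flows on coarse hyperbolic manifolds without conjugate points, arXiv:2511.03672.

\bibitem{Le} N. Lebedeva, On the fundamental group of a compact space without conjugate points, PDMI preprint (2002).

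\bibitem{LW} F. Liu and F. Wang, Entropy-expansiveness of geodesic flows on closed manifolds without conjugate points, \emph{Acta Math. Sin. (Engl. Ser.)} 32 (2016).

\bibitem{LWW} F. Liu, F. Wang and W. Wu, On the Patterson--Sullivan measure for geodesic flows on rank 1 manifolds without focal points, \emph{Discrete Contin. Dyn. Syst.} 40 (2020); arXiv:1812.04398.

\bibitem{MR} E. Mamani and R. Ruggiero, Expansive factors for geodesic flows of compact manifolds without conjugate points and with visibility universal covering, arXiv:2311.02698.

\bibitem{Man} A. Manning, Topological entropy for geodesic flows, \emph{Ann. of Math.} 110 (1979).

\bibitem{MS} P. Mathieu and A. Sisto, Deviation inequalities for random walks, \emph{Duke Math. J.} 169 (2020).

\bibitem{MO} A. Minasyan and D. Osin, Acylindrical hyperbolicity of groups acting on trees, \emph{Math. Ann.} 362 (2015); arXiv:1310.6289.

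\bibitem{Os} D. Osin, Acylindrically hyperbolic groups, \emph{Trans. Amer. Math. Soc.} 368 (2016).

\bibitem{Pa} R. Pavlov, On controlled specification and uniqueness of the equilibrium state in expansive systems, \emph{Nonlinearity} 32 (2019).

\bibitem{Si} A. Sisto, Contracting elements and random walks, \emph{J. Reine Angew. Math.} 742 (2018).

\bibitem{Wu} W. Wu, On ergodic properties of geodesic flows on uniform visibility manifolds without conjugate points, arXiv:2405.11635.

\bibitem{Ya} W. Yang, Statistically convex-cocompact actions of groups with contracting elements, \emph{Int. Math. Res. Not.} (2019).

\end{thebibliography}

\end{document}
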